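\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\def\e{{\mathrm e}}
\def\dif{{\mathrm d}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\mR{{\mathbb R}}
\def\mE{{\mathbb E}}
\def\mP{{\mathbb P}}
\def\sL{{\mathscr L}}
\def\sD{{\mathscr D}}
\def\cR{{\mathcal R}}
\def\div{\operatorname{div}}
\def\geq{\geqslant}
\def\leq{\leqslant}
\allowdisplaybreaks

\begin{document}

\title[Langevin SDEs with attractive singularities]{Langevin stochastic differential equations with attractive singularities: well-posedness, ergodicity and collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
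We consider $N$ Langevin particles whose pair potentials may tend to $-\infty$ logarithmically at collisions, as in the planar two-component Coulomb gas and in planar gravity. Repulsive singularities of any strength and a singular velocity field are also allowed. At every temperature and from every initial state there is a unique global strong solution, and it has no collisions. When the velocity field is small, the long time behavior changes at an explicit temperature $T_c$. Above $T_c$ the solution is exponentially ergodic. Below $T_c$, apart from finitely many temperatures, it collapses at exponential speed. For the gravitating gas with friction $\gamma$ we find the exact rate of collapse, $\gamma(1-T/T_c)$. The main tool is a hypocoercivity criterion which requires neither a lower bound on the potential nor a bound on its Hessian.

\bigskip
\noindent\textbf{AMS 2010 Mathematics Subject Classification:} Primary 60H10; Secondary 37A25; 82C31

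\medskip
\noindent\textbf{Keywords and Phrases:} Langevin equation; attractive singularity; Coulomb gas; Krylov's estimate; exponential ergodicity; collapse.
\end{abstract}

\maketitle

\section{Introduction and main results}

Consider $N\geq2$ particles of unit mass in $\mR^d$, $d\geq2$, and put $n=Nd$. Their positions $X_t=(X^1_t,\dots,X^N_t)$ and velocities $V_t$ obey the Langevin stochastic differential equation (SDE)
\begin{equation}\label{sde}
\left\{\begin{aligned}
&\dif X_t=V_t\dif t,&& X_0=x,\\
&\dif V_t=-\gamma V_t\dif t-\nabla U(X_t)\dif t+G(V_t)\dif t+\sigma\dif W_t,&& V_0=v.
\end{aligned}\right.
\end{equation}
Here $W$ is a Brownian motion in $\mR^n$, $\gamma>0$ is the friction, $T>0$ is the temperature, $\sigma=\sqrt{2\gamma T}$, and $G:\mR^n\to\mR^n$ is a Borel velocity field. The potential is
\begin{equation}\label{pot}
U(x)=\sum_iF(x^i)+\sum_{i<j}\phi_{ij}(r_{ij}),\qquad r_{ij}:=|x^i-x^j|.
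\end{equation}
It is defined on the connected open set $O:=\{x:r_{ij}>0\text{ for all }i<j\}$, and $Y_t=(X_t,V_t)$ takes values in $E:=O\times\mR^n$. For $G=0$ the generator is
$$
\sL:=v\cdot\nabla_x-\nabla U\cdot\nabla_v-\gamma v\cdot\nabla_v+\gamma T\Delta_v .
$$
We write $H:=\frac12|v|^2+U$ for the energy and $\mu:=\e^{-H/T}\dif x\dif v$ for the Gibbs measure, which may be infinite.

For smooth confining potentials, exponential ergodicity is known through Lyapunov functions \cite{MSH,Wu2} and through hypocoercivity \cite{DMS,Vi}. Song and Xie \cite{SX} proved strong well-posedness and exponential ergodicity for smooth non-negative potentials and $G\in L^p$; see \cite{MN} for other singular velocity fields. Singular potentials were treated in \cite{CG,CHMMS,GS}. Exponential ergodicity for any number of particles was then obtained by Herzog and Mattingly \cite{HM} for Lennard-Jones interactions, and by Lu and Mattingly \cite{LM} for repulsive Coulomb interactions. Further developments can be found in \cite{BGH,CHSG,CGP,DNT}.

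As far as we know, all results of this kind concern repulsive singularities or potentials that are bounded from below. This leaves out two basic models, the Coulomb gas with charges of both signs and the self-gravitating gas. For them $H$ is unbounded from below and has non-compact level sets, so the energy does not even exclude explosion. The condition $|\nabla^2U|\leq C(1+|\nabla U|)$ of \cite{DMS,Vi} also fails. In the overdamped planar model, attracting particles do collide, and the system can blow up in finite time \cite{FJ,FT}.

Our aim is to treat attractive and repulsive singularities together, under the following conditions.
\begin{enumerate}[{\bf(A)}]
\item $F\in C^\infty(\mR^d)$, $|\nabla F(z)|\to\infty$ as $|z|\to\infty$, and for some $c>0$ we have $\<z,\nabla F(z)\>\geq c|z||\nabla F(z)|$ when $|z|$ is large.
\item Each $\phi_{ij}$ is smooth on $(0,\infty)$, $\phi_{ij}'$ is bounded on $[1,\infty)$, and the limit
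$$
a_{ij}:=\lim_{s\downarrow0}s\phi_{ij}'(s)\quad\text{exists in }[-\infty,\infty).
$$
\end{enumerate}
Thus $a_{ij}>0$ means logarithmic attraction, while $a_{ij}=-\infty$ for every repulsive power law. The excluded value $+\infty$ would make $\mu$ infinite at all temperatures. A \emph{cluster} is a set $S\subset\{1,\dots,N\}$ with $|S|\geq2$. Put
\begin{equation}\label{Tc}
T_S:=\frac1{d(|S|-1)}\sum_{i,j\in S,\ i<j}a_{ij},\qquad T_c:=\max_ST_S,
\end{equation}
and $r(x):=1\wedge\min_{i<j}r_{ij}$.

\begin{definition}
The solution is exponentially ergodic if it has a unique invariant distribution $\pi$ and there is $c>0$ such that, for every compact $K\subset E$,
$$
\|\mP_y(Y_t\in\cdot)-\pi\|_{\rm TV}\leq C_K\e^{-ct},\qquad y\in K,\ t\geq0.
$$
It collapses exponentially if there are $c,\eps,M>0$ such that, for every compact $K\subset E$,
$$
\mP_y\big(\e^{-Mt}\leq r(X_t)\leq\e^{-\eps t}\big)\geq1-C_K\e^{-ct},\qquad y\in K,\ t\geq0.
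$$
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Assume {\bf(A)} and {\bf(B)}, and let $G\in L^p(\mR^n)$ with $n<p\leq\infty$.
\begin{enumerate}[{\bf(i)}]
\item For every $T>0$ and every $y=(x,v)\in E$, \eqref{sde} has a unique strong solution. It is defined and stays in $E$ for all $t\geq0$.
\item Let $T>T_c$. There is $\eps_0>0$ such that the solution is exponentially ergodic whenever $\|G\|_p\leq\eps_0$. If $G=0$, then $\pi=\mu/\mu(E)$.
\item Let $T<T_c$, and suppose that $T\neq T_S$ for every cluster $S$. There is $\eps_0>0$ such that the solution collapses exponentially whenever $\|G\|_p\leq\eps_0$.
\item If $G=0$ and $T<T_c$, there is no invariant distribution. The same holds for $T=T_c$, provided that
\begin{equation}\label{pure}
\phi_{ij}(s)-a_{ij}\log s\ \text{ is bounded near $0$ whenever $a_{ij}$ is finite.}
\end{equation}
\end{enumerate}
\end{theorem}

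In particular, for $G=0$ and under \eqref{pure}, \emph{the dynamics is exponentially ergodic if and only if the Gibbs measure is finite}. The static threshold \eqref{Tc} is known for log gases; see \cite{GP} for the neutral Coulomb gas and \cite{AS} for general couplings. Part (i) shows that inertia removes the collisions of the overdamped model at every temperature. Collapse then takes infinite time, and for gravitation its speed can be computed.

\begin{theorem}\label{rate}
Let $G=0$, $F(z)=\frac12|z|^2$ and $\phi_{ij}(s)=a_{ij}\log s$. Suppose that $T_S<T_c$ for every cluster $S\neq\{1,\dots,N\}$. If $0<T<T_c$, then for every $y\in E$, almost surely,
$$
\lim_{l\to\infty,\ l\in\mathbb N}\frac1l\log|X^i_l-X^j_l|=-\gamma\Big(1-\frac T{T_c}\Big)\qquad\text{for all }i\neq j.
$$
\end{theorem}

\begin{example}
\rm (a) \emph{Two-component plasma.} Let $d=2$ and $\phi_{ij}(s)=-q_iq_j\log s$, where $q_i=\pm1$ and both signs occur. A cluster of total charge $Q$ has $T_S=(|S|-Q^2)/(4|S|-4)$. Hence $T_c=1/2$.

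(b) \emph{Planar gravity.} Let $d=2$ and $\phi_{ij}(s)=\frac{\chi}{2\pi N}\log s$ with $\chi>0$. Then $T_S=\chi|S|/(8\pi N)$. For every $N$ we get the Keller--Segel value $T_c=\chi/(8\pi)$, and Theorem \ref{rate} applies in a harmonic trap.

(c) For Lennard-Jones and repulsive Coulomb or Riesz interactions we have $T_c<0$, so part (ii) applies at every temperature.
\end{example}

Three questions are left open. We do not prove non-explosion for Newton's potential $-1/s$, for which $a_{ij}=+\infty$. We do not locate the threshold for large $G$. Finally, the rate in part (ii) is not explicit.

Let us explain the mechanism and the origin of the tools. By the virial theorem, a tightly bound cluster $S$ has on average the kinetic energy of a gas at temperature $T_S$, whatever its size; see \cite{CS} for the virial identity in this setting. The bath heats the cluster and makes it expand if $T>T_S$, and cools it and makes it shrink if $T<T_S$. Theorem \ref{gap} turns this into an estimate. It says that the semigroup has a spectral gap in $L^2(\mu)$ as soon as there is a bounded vector field $Z$ with bounded derivative such that
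$$
\sD Z:=\div Z-\tfrac1T\<Z,\nabla U\>\geq1\quad\text{outside a compact subset of }O.
$$
The measure $\mu$ may be infinite, so one argument covers both ergodicity and collapse.

Corrections of the form $\<Z(x),v\>$ appear in the Lyapunov functions of \cite{Wu2,HM,LM}, where they are added to $H$ and must satisfy a pointwise inequality. Here we use a bounded function of $\<Z(x),v\>$ as a weight in $L^2(\mu)$, in the spirit of \cite{BCG}. Only the Maxwellian average of its drift needs a sign, and this is what gives the exact threshold. The compact part of $O$ is handled by a compactness argument, as in \cite{HL}. Our field $Z$ dilates or contracts each isolated cluster, and is reminiscent of Graf's field in scattering theory \cite{Gr}.

For well-posedness we combine a flux bound of Saari's type \cite{Sa} with absolute continuity, as was done for point vortices in \cite{FGP}. The Krylov estimate of \cite{SX} needs growth conditions on the force. We replace it by an $L^2$ bound on Feynman--Kac semigroups, an idea found in \cite{Wu1}, whose constants do not depend on the potential.

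Section 2 contains the estimates that hold for a general potential. Theorems \ref{main} and \ref{rate} are proved in Section 3. The letters $c$ and $C$ stand for positive constants that can vary between lines.

\section{Estimates for the solution of \eqref{sde}}

We construct local solutions in Subsection 2.1, prove Krylov's estimate in Subsection 2.2, and prove the spectral gap criterion in Subsection 2.3. The form \eqref{pot} plays no role here. In this section $O$ is any connected open subset of $\mR^n$, $U\in C^\infty(O)$, and $G\in L^p(\mR^n)$ with $n\vee2<p\leq\infty$.

\subsection{Local solutions}
Choose open sets $E_k\uparrow E$ whose closures are compact in $E$. Choose $U_k\in C_c^\infty(\mR^n)$ equal to $U$ near the projection of $\overline{E_k}$. The \emph{$k$-th truncated equation} is \eqref{sde} on $\mR^{2n}$ with $U_k$ in place of $U$.

The main theorem of \cite{SX} states that \eqref{sde} has a unique strong solution if the potential is smooth and non-negative on $\mR^n$ and $G$ is as above. (There $\sigma=1$, which is a matter of scaling.) This applies to $U_k$ plus a constant. Hence \eqref{sde} has a unique strong solution up to $\zeta:=\lim_k\tau_k$, where $\tau_k$ is the exit time from $E_k$. We denote its law by $\mP^G_y$ and its semigroup by $P^G_t$. An additional superscript $k$ refers to the truncated equation, and $G$ is omitted when it vanishes.

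Let $\hat Y=(\hat X,\hat V)$ be the Gaussian process obtained for $U=0$ and $G=0$. For $s\leq1$, the density of $\hat Y_s$ is at most $Cs^{-2n}$, and $\mE|G(\hat V_s)|^2\leq Cs^{-n/p}\|G\|_p^2$. By Khasminskii's lemma,
\begin{equation}\label{kh}
\sup_y\mE_y\exp\Big\{\lambda\int_0^t|G(\hat V_s)|^2\dif s\Big\}<\infty\qquad\text{for all }\lambda,t>0.
\end{equation}
By Girsanov's theorem, the law of a truncated solution on $[0,t]$ therefore has a density with respect to that of $\hat Y$. The second moment of this density is bounded uniformly in $y$.

\begin{lemma}\label{local}
{\bf(i)} For $t>0$, the measure $\mP^G_y(Y_t\in\cdot,\,t<\zeta)$ is absolutely continuous. If $\mP^G_y(\zeta=\infty)=1$ for almost every $y\in E$, then this holds for every $y\in E$.

\noindent{\bf(ii)} Suppose that the solution does not explode, and let $K\subset E_k$ be compact. Then for every bounded Borel function $h$ and $t\geq1$,
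\begin{equation}\label{loc}
\sup_{y\in K}|P^G_th(y)|\leq C_K\Big(t^{2n}\|P^G_{t-t^{-2}}h\|_{L^2(E_k)}+\e^{-t}\|h\|_\infty\Big).
\end{equation}
\end{lemma}

\begin{proof}
Absolute continuity follows from the comparison with $\hat Y$. Under the assumption in (i), it gives $\mP^G_y(s<\zeta<\infty)=0$ for all $s>0$, by the Markov property. Since $\zeta>0$, this proves (i).

For (ii), let $s\leq1$, $y\in K$, and let $g$ be bounded. The probability that $\hat Y$ leaves $E_k$ before time $s$ is at most $C\e^{-c/s}$. Splitting according to whether $s<\tau_k$, and applying the Cauchy--Schwarz inequality to the Girsanov density, we get
$$
|P^G_sg(y)|\leq Cs^{-n}\|g\|_{L^2(E_k)}+C\e^{-c/(2s)}\|g\|_\infty.
$$
Take $s=t^{-2}$ and $g=P^G_{t-s}h$.
\end{proof}

We shall need Gibbs measures at temperatures other than $T$. For $b>0$ put
$$
\nu_b:=\e^{-bH}\dif x\dif v,\qquad\Psi_b(v):=\gamma(1-bT)(n-b|v|^2).
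$$
A direct computation gives $\sL^*\e^{-bH}=\Psi_b\e^{-bH}$, where $\sL^*$ is the formal adjoint of $\sL$.

\begin{lemma}\label{dual}
Let $G=0$. For $b>0$, $t>0$ and Borel $h\geq0$,
\begin{equation}\label{du}
\int_E\mE_y\Big[\e^{-\int_0^t\Psi_b(V_s)\dif s}h(Y_t);\,t<\zeta\Big]\nu_b(\dif y)\leq\nu_b(h).
\end{equation}
If the solution does not explode, then $\mu$ is invariant.
\end{lemma}

\begin{proof}
Replace $\zeta$ by $\tau_k$. For a fixed Brownian path, the time-$t$ map of the truncated equation is a diffeomorphism with Jacobian $\e^{-\gamma nt}$. Viewed as a function of the end point $y'=Y_t$, the reversed path $\check Y_s:=Y_{t-s}$ solves
$$
\dif\check X_s=-\check V_s\dif s,\qquad\dif\check V_s=(\gamma\check V_s+\nabla U_k(\check X_s))\dif s+\sigma\dif\check W_s,
$$
where $\check W_s=W_{t-s}-W_t$ is a Brownian motion. Let $\check\tau_k$ be its exit time from $E_k$. Changing variables from $y$ to $y'$ turns the left-hand side of \eqref{du} into
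$$
\int h(y')\,\mE_{y'}[\mathcal M_t;\,t<\check\tau_k]\,\nu_b(\dif y'),
$$
where, by It\^o's formula, for $t<\check\tau_k$,
\begin{align*}
\log\mathcal M_t&:=bH(y')-bH(\check Y_t)+\gamma nt-\int_0^t\Psi_b(\check V_s)\dif s\\
&=-b\sigma\int_0^t\check V_s\cdot\dif\check W_s-\frac{b^2\sigma^2}2\int_0^t|\check V_s|^2\dif s.
\end{align*}
The expectation is at most $1$, and \eqref{du} follows as $k\to\infty$.

Now take $b=1/T$, so that $\Psi_b=0$. Under the measure with density $\mathcal M_{t\wedge\check\tau_k}$, the process $(\check X,-\check V)$ solves \eqref{sde} up to $t\wedge\check\tau_k$. If there is no explosion, the expectation therefore tends to $1$, and \eqref{du} is an equality.
\end{proof}

\subsection{Krylov's estimate}
Let $w=w(v)$ and $\tilde w=w\e^{-b|v|^2/4}$. Integration by parts gives
\begin{equation}\label{gs}
\int\Big(|\nabla\tilde w|^2+\frac{b^2}4|v|^2\tilde w^2\Big)\dif v=\int\Big(|\nabla w|^2+\frac{bn}2w^2\Big)\e^{-b|v|^2/2}\dif v.
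\end{equation}
The H\"older and Gagliardo--Nirenberg inequalities give
$$
\|G\tilde w\|_2\leq C\|G\|_p\|\nabla\tilde w\|_2^{n/p}\|\tilde w\|_2^{1-n/p}.
$$
Hence, for every $\eps>0$,
\begin{equation}\label{form}
\int|G|^2w^2\e^{-b|v|^2/2}\dif v\leq\|G\|_p^2\int\big(\eps|\nabla w|^2+C_\eps w^2\big)\e^{-b|v|^2/2}\dif v.
\end{equation}

\begin{lemma}\label{kry}
Let $0<b\leq1/T$ and $\lambda>0$. Let $\|\cdot\|$ be the $L^2$-norm on $\mR^{2n}$ with weight $\e^{-b(|v|^2/2+U_k)}$. For $f\in C_c^\infty(\mR^{2n})$ and $t\geq0$,
\begin{align}
\Big\|\mE^k_\cdot\Big[\e^{\lambda\int_0^t|G(V_s)|^2\dif s}f(Y_t)\Big]\Big\|&\leq\e^{Ct}\|f\|,\label{k1}\\
\|P^{G,k}_tf\|&\leq\e^{Ct}\|f\|,\label{k2}\\
\|P^{G,k}_tf-P^k_tf\|&\leq C\e^{Ct}\|G\|_p\|f\|.\label{k3}
\end{align}
The constant $C$ depends only on $n,p,\gamma,T,b,\lambda$ and an upper bound for $\|G\|_p$.
\end{lemma}

\begin{proof}
First let $G\in C_c^\infty$. All the functions below are then in the Schwartz class, as one sees by differentiating the flow. In this proof $\sL$ is the truncated generator. Since $\Psi_b\leq\gamma n$,
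$$
2\<u,\sL u\>=\<u,\Psi_bu\>-\sigma^2\|\nabla_vu\|^2\leq\gamma n\|u\|^2-\sigma^2\|\nabla_vu\|^2.
$$
The function in \eqref{k1} solves $\partial_tu=\sL u+\lambda|G|^2u$. By \eqref{form} with $\eps$ small, $\frac{\dif}{\dif t}\|u\|^2\leq C\|u\|^2$, which proves \eqref{k1}.

Next, $u=P^{G,k}_tf$ solves $\partial_tu=\sL u+G\cdot\nabla_vu$. In the same way,
$$
\frac{\dif}{\dif t}\|u\|^2+\frac{\sigma^2}2\|\nabla_vu\|^2\leq C\|u\|^2.
$$
This gives \eqref{k2} and $\int_0^t\|\nabla_vu\|^2\dif s\leq C\e^{Ct}\|f\|^2$. The difference $w=u-P^k_tf$ solves $\partial_tw=\sL w+G\cdot\nabla_vu$ with $w_0=0$. Using \eqref{form} once more,
\begin{align*}
\frac{\dif}{\dif t}\|w\|^2&\leq\gamma n\|w\|^2-\sigma^2\|\nabla_vw\|^2+2\|Gw\|\|\nabla_vu\|\\
&\leq C\|w\|^2+C\|G\|_p^2\|\nabla_vu\|^2,
\end{align*}
and \eqref{k3} follows.

For general $G$, take $G_l\in C_c^\infty$ with $\|G_l\|_p\leq\|G\|_p$ converging to $G$ in $L^p$, or almost everywhere if $p=\infty$. Then $\int_0^t|G_l-G|^2(\hat V_s)\dif s\to0$ in mean. The Girsanov densities converge in probability, and they are bounded in $L^2$ because \eqref{kh} holds uniformly in $l$. So the three functions above converge pointwise, and Fatou's lemma completes the proof.
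\end{proof}

\subsection{A criterion for the spectral gap}
In this subsection $\|\cdot\|$ is the norm of $L^2(\mu)$. Put $\Pi f:=\mu(f)/\mu(E)$ if $\mu$ is finite, and $\Pi f:=0$ otherwise.

\begin{theorem}\label{gap}
Let $G=0$, and suppose that the solution does not explode.

\noindent{\bf(i)} If $\mu(E)=\infty$, there is no invariant distribution.

\noindent{\bf(ii)} Suppose that $Z:O\to\mR^n$ is smooth, that $Z$ and $\nabla Z$ are bounded, and that $\sD Z\geq1$ outside a compact set $K\subset O$. Then there are $c,C>0$ such that
$$
\|P_tf-\Pi f\|\leq C\e^{-ct}\|f\|,\qquad f\in L^2(\mu),\ t\geq0.
$$
\end{theorem}

\begin{proof}
\emph{Step 1: the energy identity.} Let $f\in C_c^\infty(E)$, plus a constant if $\mu$ is finite, and put $u_s=P_sf$. This is a bounded pointwise limit of solutions of the truncated equations, so $\partial_su=\sL u$ on $(0,\infty)\times E$ in the sense of distributions. By H\"ormander's theorem \cite{Ho}, every such solution is smooth. By the closed graph theorem, its $C^1$-norm on a compact set is bounded by a constant times its $L^2$-norm on a neighborhood of that set.

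The process $M_s=u_{t-s}(Y_s)$ is a bounded martingale whose bracket has derivative $\sigma^2|\nabla_vu_{t-s}(Y_s)|^2$. Since $\mu$ is invariant by Lemma \ref{dual},
\begin{equation}\label{en}
\|f\|^2-\|u_t\|^2=\sigma^2\int_0^t\|\nabla_vu_s\|^2\dif s.
\end{equation}
By density, \eqref{en} holds for all $f\in L^2(\mu)$. We also note that
\begin{equation}\label{rigid}
\partial_su=\sL u\ \text{ and }\ \nabla_vu=0\quad\Longrightarrow\quad u\text{ is constant}.
\end{equation}
Indeed, in this case $\partial_su=v\cdot\nabla_xu$ with $u$ independent of $v$. Thus $\partial_su=0$ and $\nabla_xu=0$, and $O$ is connected.

Suppose that $\mu(E)=\infty$. By \eqref{en} and \eqref{rigid}, the contraction $P_1$ has no non-zero fixed point in $L^2(\mu)$. The mean ergodic theorem gives $l^{-1}\sum_{j<l}P_jf\to0$ in $L^2(\mu)$ for $f\in C_c(E)$, and hence almost everywhere along a subsequence. An invariant distribution $\pi$ would be absolutely continuous by Lemma \ref{local}. Bounded convergence would then give $\pi(f)=0$ for all such $f$, which is impossible. This proves (i).

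\medskip
\emph{Step 2: the multiplier.} For $\eps>0$, define
$$
w:=\eps^{-1}\arctan(\eps\<Z,v\>),\qquad\theta:=(1+\eps^2\<Z,v\>^2)^{-1}.
$$
Both $w$ and $\nabla_vw=\theta Z$ are bounded, and
$$
\sL w=\theta\big(\<v,\nabla Z\,v\>-\<Z,\nabla U\>-\gamma\<Z,v\>\big)+\gamma T\eps|Z|^2\arctan''(\eps\<Z,v\>).
$$
By assumption,
$$
-\<Z,\nabla U\>=T(\sD Z-\div Z)\geq T(1-C1_K-\div Z)=:\psi(x),
$$
and $\psi$ is bounded. Hence
$$
\sL w\geq\Gamma:=\theta\big(\<v,\nabla Z\,v\>+\psi-\gamma\<Z,v\>\big)-C\eps,\qquad|\Gamma|\leq C(1+|v|^2).
$$
Let a bar denote the average in $v$ with respect to the centered Gaussian measure of covariance $T\,\mathrm{Id}$. As $\eps\to0$, $\bar\Gamma$ converges uniformly on $O$ to $T\div Z+\psi=T(1-C1_K)$. Fix $\eps$ such that $\bar\Gamma\geq T/2-C1_K$.

For a function $u$ on $E$, write $u=\bar u+u'$. The Gaussian Poincar\'e inequality and \eqref{gs} give $\|(1+|v|)u'\|\leq C\|\nabla_vu\|$. Since $\mu((\Gamma-\bar\Gamma)\bar u^2)=0$, it follows that
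$$
|\mu((\Gamma-\bar\Gamma)u^2)|\leq C\|u\|\|\nabla_vu\|+C\|\nabla_vu\|^2.
$$
Consequently,
\begin{equation}\label{coer}
\mu(\Gamma u^2)\geq\tfrac T4\|u\|^2-C\|1_Ku\|^2-C\|\nabla_vu\|^2.
\end{equation}

Return to $f$, $u$ and $M$ as in Step 1. The process $w(Y_s)M_s^2$ is bounded. Its drift is the value at $(t-s,Y_s)$ of
$$
u^2\sL w+\sigma^2w|\nabla_vu|^2+2\sigma^2u\nabla_vu\cdot\nabla_vw\ \geq\ \Gamma u^2-C|\nabla_vu|^2-C|u||\nabla_vu|.
$$
By \eqref{gs} and \eqref{en}, the right-hand side is integrable with respect to $\dif s\otimes\mu$. We may therefore localize, take expectations, and integrate the starting point against $\mu$. The boundary terms are at most $C\|f\|^2$. With \eqref{coer}, \eqref{en} and Young's inequality, we obtain
\begin{equation}\label{obs}
\int_0^t\|u_s\|^2\dif s\leq C_*\|f\|^2+C_*\int_0^t\|1_Ku_s\|^2\dif s,
\end{equation}
where $C_*$ does not depend on $t$ or $f$.

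\medskip
\emph{Step 3: removal of the local term.} It suffices to show that some $P_t$ has norm less than $1$ on $\ker\Pi$. Suppose not. Then there are $f_l\in\ker\Pi$, of the form used in Step 1, with $\|f_l\|=1$ and $\|P_lf_l\|\to1$. Fix $t>C_*$ and put $u^l_s=P_sf_l$. By \eqref{en},
$$
\int_0^t\|u^l_s\|^2\dif s\to t,\qquad\int_0^t\|\nabla_vu^l_s\|^2\dif s\to0.
$$
Any weak limit of $u^l$ in $L^2(\dif s\otimes\mu)$ is constant by \eqref{rigid}. It takes values in $\ker\Pi$, so it is zero. The $C^1$-bound of Step 1 now shows that $u^l\to0$ locally uniformly on $(0,t)\times E$.

Moreover $\|u^l_s\|\leq1$, and $\int_0^t\||v|u^l_s\|^2\dif s$ is bounded by \eqref{gs}. These bounds control the times near $0$ and $t$ and the large velocities. Hence $\int_0^t\|1_Ku^l_s\|^2\dif s\to0$. Then \eqref{obs} yields $t\leq C_*$, a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{rate}}

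From now on $U$ is given by \eqref{pot} and satisfies {\bf(A)} and {\bf(B)}. By {\bf(A)}, $F(z)/|z|\to\infty$. By {\bf(B)}, for any real $a'_{ij}>a_{ij}$,
\begin{equation}\label{phi}
\phi_{ij}(s)\geq a'_{ij}\log s-C(1+s),\qquad s>0.
\end{equation}
In particular, there is $C_0>0$ such that
\begin{equation}\label{low}
U(x)\geq|x|+C_0\log r(x)-C.
\end{equation}
We first recall the power counting for the partition function.

\begin{lemma}\label{part}
The measure $\nu_b$ is finite if $bT_c<1$. It is infinite if $bT_c>1$, and also if $bT_c=1$ and \eqref{pure} holds.
\end{lemma}

\begin{proof}
Let $bT_c<1$. Choose $a'_{ij}>a_{ij}$ such that the numbers $T'_S$, defined from them as in \eqref{Tc}, satisfy $bT'_S<1$. By \eqref{phi}, $\e^{-bU}\leq C\e^{-|x|}\prod r_{ij}^{-ba'_{ij}}$.

Given $x\in O$, go through the pairs in order of increasing distance, and keep a pair if it joins two different components of the graph built so far. This produces a spanning tree with edge lengths $\rho_1\leq\dots\leq\rho_{N-1}$. If $i$ and $j$ first become connected at step $l$, then $\rho_l\leq r_{ij}\leq N\rho_l$. Let $e_l$ be the sum of $a'_{ij}$ over these pairs.

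There are finitely many ordered trees. On the set where a given one occurs, use $x^1$ and the edge vectors as coordinates. The integral of $\e^{-bU}$ over this set is at most
\begin{equation}\label{sector}
C\int_{0<\rho_1\leq\dots\leq\rho_{N-1}}\e^{-c\rho_{N-1}}\prod_l\rho_l^{\,d-be_l}\frac{\dif\rho_l}{\rho_l}.
\end{equation}
Integrating in $\rho_1,\rho_2,\dots$ in turn, we see that \eqref{sector} is finite if all partial sums of the exponents are positive. They are, because
\begin{equation}\label{sums}
\sum_{l\leq j}(d-be_l)=\sum_Sd(|S|-1)(1-bT'_S),
\end{equation}
where $S$ runs over the components with at least two points after $j$ steps.

Conversely, let $T_S=T_c\geq1/b$. Consider the configurations in which $S$ lies in the unit ball with all its distances comparable to $2^{-l}$, while the other particles stay in fixed, well separated balls away from it. These sets can be chosen disjoint for different $l$, with volume of order $2^{-ld(|S|-1)}$. On them $U=-d(|S|-1)T_c\,l\log2+o(l)$, and the error is $O(1)$ under \eqref{pure}. Summing over $l$ gives the claim.
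\end{proof}

The next lemma provides the vector field required by Theorem \ref{gap}.

\begin{lemma}\label{field}
Suppose that $T\neq T_S$ for every cluster $S$. There is a smooth field $Z$ on $O$, bounded together with $\nabla Z$, such that $\sD Z\geq1$ outside a compact subset of $O$.
\end{lemma}

\begin{proof}
Call a field admissible if it is smooth on $O$ and bounded together with its derivative. Put $g_{ij}:=r_{ij}\phi'_{ij}(r_{ij})$ and
$$
\cR_1:=\sum_{i<j}(1+|g_{ij}|)1_{\{r_{ij}\leq1\}},\qquad\cR_2:=1+\sum_i|\nabla F(x^i)|,\qquad\cR:=\cR_1+\cR_2.
$$

\emph{Step 1: the singular set.} We claim that there is $c_0>0$ with the following property. For every $\eta>0$ there are $\delta_\eta>0$ and an admissible $Z_\eta$ such that
\begin{equation}\label{Zeta}
\sD Z_\eta\geq c_0\sum_{i<j}(1+|g_{ij}|)1_{\{r_{ij}\leq\delta_\eta\}}-\eta\cR.
\end{equation}

For a cluster $S$ with barycenter $x^S$, let $Z_S$ have components $x^i-x^S$ for $i\in S$ and $0$ for $i\notin S$. Given a small $\delta\in(0,1)$ and a large $\Lambda$, define
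$$
\rho_S:=\Big(\sum_{i,j\in S,\ i<j}r_{ij}^2\Big)^{1/2},\qquad\delta_S:=\Big(\delta^{-2}+\sum_{i\in S,\ j\notin S}r_{ij}^{-2}\Big)^{-1/2}.
$$
The gradients of $\rho_S$ and $\delta_S$ are bounded by a constant depending only on $N$, and $|Z_S|\leq\rho_S$. Fix a smooth $\chi:\mR\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Set
$$
\chi_S:=\chi\Big(\frac{\log(\delta_S/\rho_S)}{\log\Lambda}\Big),\qquad s_S:=\operatorname{sign}(T-T_S),\qquad Z_\eta:=\sum_Ss_S\chi_SZ_S.
$$
On the support of $\chi_S$ we have $\rho_S\leq\delta_S/\Lambda\leq\delta$ and $|Z_S||\nabla\chi_S|\leq C/\log\Lambda$. Hence $Z_\eta$ is admissible.

On the same support, a pair with $i\in S$ and $j\notin S$ contributes at most $\rho_S|\phi'_{ij}(r_{ij})|$ to $|\<Z_S,\nabla U\>|$. This is at most $|g_{ij}|/\Lambda$ if $r_{ij}\leq1$, and at most $C\delta$ otherwise. The confinement contributes at most $\delta\cR_2$. Therefore
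$$
\Big|\sD(\chi_SZ_S)-\chi_S\Big(d(|S|-1)-\frac1T\sum_{i,j\in S,\ i<j}g_{ij}\Big)\Big|\leq C\Big(\frac1{\log\Lambda}+\delta\Big)\cR.
$$
For all sufficiently small $\delta$, and with $c_0$ independent of $\delta$ and $\Lambda$, we have on the support of $\chi_S$
$$
s_S\Big(d(|S|-1)-\frac1T\sum_{i,j\in S,\ i<j}g_{ij}\Big)\geq c_0\sum_{i,j\in S,\ i<j}(1+|g_{ij}|).
$$
Indeed, if $T_S$ is finite, the $g_{ij}$ are bounded and the left-hand side is close to $d(|S|-1)|1-T_S/T|>0$. If $T_S=-\infty$, then $s_S=1$, at least one $g_{ij}$ tends to $-\infty$, and those that do not are bounded. Choose $\delta$ and $\Lambda$ so that the total error is at most $\eta\cR$.

It remains to show that every sufficiently close pair $\{i,j\}$ belongs to a cluster with $\chi_S=1$. Start from $S=\{i,j\}$. If $\chi_S<1$, then $\delta_S<\Lambda^2\rho_S$. So either $\delta\leq C\Lambda^2\rho_S$, or some particle outside $S$ is within distance $C\Lambda^2\rho_S$ of $S$. In the second case we add it to $S$, which multiplies $\rho_S$ by at most $C\Lambda^2$, and repeat. If $r_{ij}\leq\delta_\eta:=(C\Lambda^2)^{-N-1}\delta$, the first case never occurs. The procedure then ends with $\chi_S=1$, and \eqref{Zeta} is proved.

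\medskip
\emph{Step 2: large positions.} Let $Z_\infty$ have components $-x^i/\sqrt{1+|x^i|^2}$. It is admissible, and {\bf(A)} and {\bf(B)} give
$$
\sD Z_\infty\geq c\cR_2-C\cR_1-C.
$$
By \eqref{Zeta}, also $\sD Z_\eta\geq c_0\cR_1-\eta\cR-C_\eta$. Choose first $\eps$ and then $\eta'$ small. A suitable multiple $Z'$ of $Z_{\eta'}+\eps Z_\infty$ then satisfies
$$
\sD Z'\geq2\cR-C_1
$$
for some $C_1>0$. Finally take $\eta:=c_0/(2C_1)$. By \eqref{Zeta},
$$
\sD(Z_\eta+\eta Z')\geq c_01_{\{r\leq\delta_\eta\}}+\eta\cR-c_0/2.
$$
The right-hand side is at least $c_0/2$ unless $r>\delta_\eta$ and $\cR<c_0/\eta$. These two conditions define a relatively compact subset of $O$. So $Z:=(2/c_0)(Z_\eta+\eta Z')$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $b\in(0,1/T]$ with $bC_0<1/2$. By \eqref{low} and since $d\geq2$,
\begin{equation}\label{int}
\int_E(1+|v|)\,r(x)^{-3/2}\,\dif\nu_b<\infty.
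\end{equation}

{\bf(i)} We only have to show that $\zeta=\infty$. First let $G=0$, and put $\Theta(x):=\sqrt{1+|x|^2}+\sum_{i<j}r_{ij}^{-1/2}$. Then $|\nabla\Theta|\leq Cr^{-3/2}$. Since $\Psi_b\leq\gamma n$, Lemma \ref{dual} and \eqref{int} give
$$
\int_E\mE_y\int_0^{t\wedge\zeta}\Big|\frac{\dif}{\dif s}\Theta(X_s)\Big|\dif s\,\nu_b(\dif y)\leq Ct\e^{\gamma nt}\int_E|v|\,r^{-3/2}\dif\nu_b<\infty.
$$
So for almost every $y$, almost surely, $X$ stays in a compact subset of $O$ on $[0,t\wedge\zeta)$. The force is then bounded, and hence so is $V$. Thus $\zeta>t$. Lemma \ref{local}(i) extends non-explosion to every $y$.

Now let $G\in L^p$. In \eqref{k1} take $0\leq f\in C_c^\infty(E)$, let $k\to\infty$ by Fatou's lemma, and then let $f\uparrow1$. We obtain
$$
\int_E\Big(\mE_y\exp\Big\{\frac1{2\sigma^2}\int_0^t|G(V_s)|^2\dif s\Big\}\Big)^2\nu_b(\dif y)\leq\e^{Ct}\nu_b(E)<\infty,
$$
where the expectation refers to the solution with $G=0$. So Novikov's condition holds for almost every $y$. For such $y$, Girsanov's theorem produces a weak solution of \eqref{sde} that stays in $E$ on $[0,t]$. Local uniqueness gives $\mP^G_y(\zeta>t)=1$, and we conclude again by Lemma \ref{local}(i).

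Since there is no explosion, $P^{G,k}_tf\to P^G_tf$ pointwise for $f\in C_c^\infty(E)$. By Fatou's lemma and density, \eqref{k2} and \eqref{k3} therefore hold for the semigroups $P^G_t$ and $P_t$, both in $L^2(\nu_b)$ and in $L^2(\mu)$.

\medskip
{\bf(ii)} and {\bf(iii)}. In both cases $T\neq T_S$ for all $S$. Let $\|\cdot\|$ be the norm of $L^2(\mu)$. By Lemma \ref{field} and Theorem \ref{gap}, there is $t_0$ with $\|P_{t_0}-\Pi\|\leq1/4$. By \eqref{k3}, there is $\eps_0>0$ such that $\|P^G_{t_0}-P_{t_0}\|\leq1/4$ whenever $\|G\|_p\leq\eps_0$. Since $P^G_{t_0}\Pi=\Pi$,
$$
\|(1-\Pi)P^G_{t_0}f\|\leq\tfrac12\|(1-\Pi)f\|.
$$
Iterating and using \eqref{k2}, we get
\begin{equation}\label{dec}
\|(1-\Pi)P^G_tf\|\leq C\e^{-ct}\|f\|,\qquad t\geq0.
\end{equation}

Let $T>T_c$, so that $\mu$ is finite by Lemma \ref{part}. For $s\in[0,1]$,
$$
|\Pi P^G_{t+s}f-\Pi P^G_tf|=|\Pi P^G_s(1-\Pi)P^G_tf|\leq C\e^{-ct}\|f\|.
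$$
Hence $\Pi P^G_tf$ converges exponentially fast. Its limit is a bounded positive functional on $L^2(\mu)$ which is invariant under $P^G_t$ and equals $1$ at $f=1$. It is therefore given by an invariant distribution $\pi$, and $\pi=\mu/\mu(E)$ if $G=0$. Thus $\|P^G_tf-\pi(f)\|\leq C\e^{-ct}\|f\|$. Applying \eqref{loc} to $h=f-\pi(f)$ with $|f|\leq1$ gives the bound in total variation. This bound also shows that $\pi$ is unique, which proves (ii).

Let $T<T_c$. Then $\mu$ is infinite and $\Pi=0$. For $A_t:=\{H\geq-\eps t\}$ we have
$$
\mu(A_t)\leq\e^{(1/T-b)\eps t}\nu_b(E).
$$
If $\eps$ is small, \eqref{dec} and \eqref{loc} give $\mP^G_y(Y_t\in A_t)\leq C_K\e^{-ct}$ for $y\in K$. Outside $A_t$, \eqref{low} gives $r\leq C\e^{-\eps t/C_0}$.

For $B_t:=\{r<\e^{-Mt}\}$ we have $\nu_b(B_t)\leq C\e^{-Mt}$ by \eqref{int}. If $M$ is large, \eqref{k2} in $L^2(\nu_b)$ and \eqref{loc} give $\mP^G_y(Y_t\in B_t)\leq C_K\e^{-ct}$. After decreasing $\eps$, this proves (iii).

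\medskip
{\bf(iv)} This follows from Lemma \ref{part} and Theorem \ref{gap}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
Since $F$ is quadratic, the center of mass decouples. The orthogonal projection of $Y$ onto $\{\sum_ix^i=0,\ \sum_iv^i=0\}$ solves \eqref{sde} in dimension $m:=d(N-1)$, with the restriction of $U$ as potential. The distances $r_{ij}$ are unchanged. We keep the notation $Y$, $H$, $\nu_b$, $\Psi_b$ for this reduced system, with $m$ in place of $n$. Note that $\sum_{i<j}a_{ij}=mT_c$. Put
$$
I_t:=\int_0^t|V_s|^2\dif s.
$$

\emph{Step 1: comparison with the critical Gibbs measure.} Define
$$
R(x,v):=\kappa|v|^2+\delta|x|^2+\delta\log\frac{2|x|}{\min_{i<j}r_{ij}},\qquad\kappa:=\frac1{2T_c}\Big(1-\frac T{2T_c}\Big).
$$
Each of the three terms is non-negative. We claim that for a small fixed $\delta>0$ we have $\nu_b(\e^R)<\infty$ for all $b<1/T_c$ close enough to $1/T_c$.

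For such $b$ we have $\kappa,\delta<b/2$, which takes care of the Gaussian factors. In \eqref{sector}, where we may now take $a'_{ij}=a_{ij}$, the logarithm adds the factor $(\rho_{N-1}/\rho_1)^\delta$. This lowers the partial sums \eqref{sums} with $j<N-1$ by $\delta$ and leaves the last one unchanged. The former involve only proper clusters, so they are bounded away from zero uniformly in $b\leq1/T_c$. The claim follows.

Apply Lemma \ref{dual} with $h=\e^R$ at the times $l\in\mathbb N$, and sum with weights $l^{-2}$. For almost every starting point we get, almost surely,
$$
R(Y_l)\leq\gamma(1-bT)(ml-bI_l)+O(\log l).
$$
Since $R\geq0$ and $bT<1$, this shows that $I_l=O(l)$. Letting $b\uparrow1/T_c$ along a sequence, we arrive at
\begin{equation}\label{R}
0\leq R(Y_l)\leq\frac\gamma{T_c}\Big(1-\frac T{T_c}\Big)(mT_cl-I_l)+o(l).
\end{equation}

\emph{Step 2: the virial identity.} Let $J:=\<x,v\>+\frac\gamma2|x|^2$, so that $J\geq-|v|^2/(2\gamma)$. Since $\<x,\nabla U\>=|x|^2+mT_c$, It\^o's formula gives
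$$
mT_ct-I_t=J(Y_0)-J(Y_t)-\int_0^t|X_s|^2\dif s+\sigma\int_0^tX_s\cdot\dif W_s.
$$
The sum of the last two terms is almost surely bounded from above, uniformly in $t$. Hence
\begin{equation}\label{vir}
mT_cl-I_l\leq\frac1{2\gamma}|V_l|^2+O(1).
\end{equation}
Inserting this in \eqref{R}, we find
$$
R(Y_l)\leq\frac1{2T_c}\Big(1-\frac T{T_c}\Big)|V_l|^2+o(l).
$$
The coefficient of $|V_l|^2$ is smaller than $\kappa$. Therefore $|V_l|^2=o(l)$ and $R(Y_l)=o(l)$. By \eqref{R} and \eqref{vir}, it follows that $I_l=mT_cl+o(l)$.

\medskip
\emph{Step 3: the energy balance.} By It\^o's formula and the law of large numbers for martingales,
\begin{align*}
H(Y_l)&=H(Y_0)+\gamma(mTl-I_l)+\sigma\int_0^lV_s\cdot\dif W_s\\
&=-\gamma m(T_c-T)l+o(l).
\end{align*}
On the other hand, $R(Y_l)=o(l)$ implies that $|X_l|^2+|V_l|^2=o(l)$, and that $\log r_{ij}(X_l)=\log|X_l|+o(l)$ for every pair. Thus
$$
H(Y_l)=mT_c\log|X_l|+o(l).
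$$
Comparing the two expressions for $H(Y_l)$ proves the theorem for almost every starting point. The assertion is invariant under a unit time shift, and the law of $Y_1$ is absolutely continuous by Lemma \ref{local}. So it holds for every starting point.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} Andreasson R. and Svensson L.: Critical temperatures and collapsing of two-dimensional log gases. Preprint (2025).

\bibitem{BCG} Bakry D., Cattiaux P. and Guillin A.: Rate of convergence for ergodic continuous Markov processes: Lyapunov versus Poincar\'e. {\it J. Funct. Anal.} {\bf254} (2008).

\bibitem{BGH} Baudoin F., Gordina M. and Herzog D. P.: Gamma calculus beyond Villani and explicit convergence estimates for Langevin dynamics with singular potentials. {\it Arch. Ration. Mech. Anal.} {\bf241} (2021).

\bibitem{CHSG} Camrud E., Herzog D. P., Stoltz G. and Gordina M.: Weighted $L^2$-contractivity of Langevin dynamics with singular potentials. {\it Nonlinearity} {\bf35} (2022).

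\bibitem{CS} Chavanis P.-H. and Sire C.: Virial theorem and dynamical evolution of self-gravitating Brownian particles in an unbounded domain. II. Inertial models. {\it Phys. Rev. E} {\bf73} (2006).

\bibitem{CGP} Chen Z.-Q., Grothaus M. and Pfohl O.: Hypocoercivity for Hamiltonian diffusions with singular drift. arXiv:2607.02777.

\bibitem{CG} Conrad F. and Grothaus M.: Construction, ergodicity and rate of convergence of $N$-particle Langevin dynamics with singular potentials. {\it J. Evol. Equ.} {\bf10} (2010).

\bibitem{CHMMS} Cooke B., Herzog D. P., Mattingly J. C., McKinley S. A. and Schmidler S. C.: Geometric ergodicity of two-dimensional Hamiltonian systems with a Lennard-Jones-like repulsive potential. {\it Commun. Math. Sci.} {\bf15} (2017).

\bibitem{DMS} Dolbeault J., Mouhot C. and Schmeiser C.: Hypocoercivity for linear kinetic equations conserving mass. {\it Trans. Amer. Math. Soc.} {\bf367} (2015).

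\bibitem{DNT} Duong M. H., Nguyen H. D. and Tao W.: Ergodicity and asymptotic limits for Langevin interacting systems with singular forces and multiplicative noises. arXiv:2601.04974.

\bibitem{FGP} Flandoli F., Gubinelli M. and Priola E.: Full well-posedness of point vortex dynamics corresponding to stochastic 2D Euler equations. {\it Stochastic Process. Appl.} {\bf121} (2011).

\bibitem{FJ} Fournier N. and Jourdain B.: Stochastic particle approximation of the Keller--Segel equation and two-dimensional generalization of Bessel processes. {\it Ann. Appl. Probab.} {\bf27} (2017).

\bibitem{FT} Fournier N. and Tardy Y.: Collisions of the supercritical Keller--Segel particle system. arXiv:2110.08490.

\bibitem{Gr} Graf G. M.: Asymptotic completeness for $N$-body short-range quantum systems: a new proof. {\it Comm. Math. Phys.} {\bf132} (1990).

\bibitem{GS} Grothaus M. and Stilgenbauer P.: A hypocoercivity related ergodicity method for singularly distorted non-symmetric diffusions. {\it Integral Equations Operator Theory} {\bf83} (2015).

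\bibitem{GP} Gunson J. and Panta L. S.: Two-dimensional neutral Coulomb gas. {\it Comm. Math. Phys.} {\bf52} (1977).

\bibitem{HL} Han-Kwan D. and L\'eautaud M.: Geometric analysis of the linear Boltzmann equation I. Trend to equilibrium. {\it Ann. PDE} {\bf1} (2015).

\bibitem{HM} Herzog D. P. and Mattingly J. C.: Ergodicity and Lyapunov functions for Langevin dynamics with singular potentials. {\it Comm. Pure Appl. Math.} {\bf72} (2019).

\bibitem{Ho} H\"ormander L.: Hypoelliptic second order differential equations. {\it Acta Math.} {\bf119} (1967).

\bibitem{LM} Lu Y. and Mattingly J. C.: Geometric ergodicity of Langevin dynamics with Coulomb interactions. {\it Nonlinearity} {\bf33} (2020).

\bibitem{MSH} Mattingly J. C., Stuart A. M. and Higham D. J.: Ergodicity for SDEs and approximations: locally Lipschitz vector fields and degenerate noise. {\it Stochastic Process. Appl.} {\bf101} (2002).

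\bibitem{MN} Mian B. and Nguyen H. D.: Lyapunov functions for the Langevin equation with dissipative damping. arXiv:2611.01187.

\bibitem{Sa} Saari D. G.: Improbability of collisions in Newtonian gravitational systems. {\it Trans. Amer. Math. Soc.} {\bf162} (1971).

\bibitem{SX} Song R. and Xie L.: Well-posedness and long time behavior of singular Langevin stochastic differential equations. {\it Stochastic Process. Appl.} {\bf130} (2020).

\bibitem{Vi} Villani C.: Hypocoercivity. {\it Mem. Amer. Math. Soc.} {\bf202} (2009).

\bibitem{Wu1} Wu L.: A deviation inequality for non-reversible Markov processes. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf36} (2000).

\bibitem{Wu2} Wu L.: Large and moderate deviations and exponential convergence for stochastic damping Hamiltonian systems. {\it Stochastic Process. Appl.} {\bf91} (2001).

\end{thebibliography}

\end{document}
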